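\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem*{condS}{Condition S}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BA}{\mathbf A}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\sh}{\mathsf h}
\newcommand{\sG}{\mathsf G}
\newcommand{\sM}{\mathsf M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The quasi-periodic Bethe--Sommerfeld property]{The quasi-periodic Bethe--Sommerfeld property --- An elimination scheme with applications to Dirac operators}
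\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Dirac operators in $\R^d$, $d\ge2$, whose electric, magnetic and mass potentials are quasi-periodic trigonometric polynomials of arbitrary size. For almost every choice of the frequencies, and for all phases, we prove that the spectrum contains two semi-axes and is purely absolutely continuous on them. The result holds for a class of elliptic systems which also contains the Pauli and magnetic Schr\"odinger operators. The principal symbol may have multiple eigenvalues, and the order of the perturbation may be only one less than that of the operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Bethe--Sommerfeld property}
A self-adjoint operator has the \emph{Bethe--Sommerfeld property} if its spectrum contains a semi-axis in each direction in which it is unbounded. For smooth periodic Schr\"odinger operators in every dimension $d\ge2$ this was proved by Parnovski \cite{Par}, after work by Skriganov, Veliev and many others; see \cite{Kuc}. Parnovski and Sobolev \cite{PS} allowed scalar periodic perturbations of any lower order, and in particular magnetic potentials.

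The quasi-periodic problem is much harder. The fibre operators no longer have discrete spectrum, and infinitely many scales of small denominators must be controlled at one prescribed energy. Karpeshina and Shterenberg \cite{KS} treated a class of planar Schr\"odinger operators. Karpeshina, Parnovski and Shterenberg \cite{KPS} then proved that the absolutely continuous spectrum of $-\Delta+V$ contains a semi-axis for all $d\ge2$, when $V$ is a trigonometric polynomial with generic frequencies.

For systems, Lagac\'e, Morozov, Parnovski, Pfirsch and Shterenberg \cite{LMPPS} developed an almost periodic gauge transform and found asymptotics of the density of states. Their Bethe--Sommerfeld theorem requires periodic coefficients, and either a principal symbol with simple eigenvalues or an uncoupled operator. It applies to periodic Dirac operators in the plane, but not to the electromagnetic Dirac operator in $\R^3$.

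Here we prove the Bethe--Sommerfeld property for quasi-periodic Dirac operators in all dimensions $d\ge2$, and we exclude singular spectrum at high energy. Two difficulties are absent from \cite{KPS}. First, the potential is as large as the difference between the free energies of the plane waves which it couples, however high the energy. Thus the eigenfunctions are not close to plane waves. Second, spin splits the Fermi surface into sheets which may touch, and which need not all be smooth or convex.

\subsection{Description of the results for the Dirac operator and for elliptic systems}
For $\omega=(\omega_1,\dots,\omega_l)\in(\R^d)^l$ and $n\in\R^l$, write $n\omega=\sum n_i\omega_i\in\R^d$ and $\omega x=(\omega_i\cdot x)_i\in\R^l$. Let $\mathbb T^l=(\R/2\pi\Z)^l$, and let $\gamma_0,\dots,\gamma_d$ be anticommuting Hermitian matrices with $\gamma_j^2=I$.

\begin{thm}\label{thm:dirac}
Let $d\ge2$, $l\ge1$, and let $A_1,\dots,A_d,W,V$ be real trigonometric polynomials on $\mathbb T^l$. For almost every $\omega$ there is $\lambda_0>0$ such that, for every $\varphi\in\mathbb T^l$, the spectrum of
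\[
\sum_{j=1}^d\gamma_j\big(-i\partial_j-A_j(\omega x+\varphi)\big)+W(\omega x+\varphi)\gamma_0+V(\omega x+\varphi)
\]
contains $(-\infty,-\lambda_0]\cup[\lambda_0,\infty)$ and is purely absolutely continuous there.
\end{thm}

We now describe the general class. Let $\mathbf a_0(\xi)$ be a Hermitian $m\times m$ matrix of homogeneous polynomials of degree $\alpha\ge1$ such that
\[
\mathbf a_0(\xi)=|\xi|^\alpha\sum_ka_k\Pi_k(\xi).
\]
Here the $a_k$ are distinct non-zero reals, and the spectral projections $\Pi_k$ may have any rank. Let $b_n(\xi,\omega)$, $n\in\Z^l$, be matrix polynomials in $(\xi,\omega)$ of degree at most $\alpha-1$ in $\xi$. Assume that $b_{-n}=b_n^*$ and that only finitely many are non-zero. Using Weyl quantisation, put
\[
\BA_{\omega,\varphi}=\mathbf a_0(-i\nabla)+\operatorname{Op}^w\Big(\sum_nb_n(\xi,\omega)e^{in\cdot(\omega x+\varphi)}\Big).
\]
This operator is self-adjoint in $L^2(\R^d;\C^m)$ on the Sobolev space $H^\alpha$.

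\begin{condS}
If $b_n^0$ is the part of $b_n$ of degree $\alpha-1$ in $\xi$, then $\Pi_k(\xi)b_n^0(\xi,\omega)\Pi_k(\xi)$ is a scalar multiple of $\Pi_k(\xi)$ for all $k,n,\omega$ and $\xi\ne0$.
\end{condS}

The condition is automatic for simple eigenvalues. It places no restriction on the coupling between different eigenvalues, or on the terms of order below $\alpha-1$.

\begin{thm}\label{thm:main}
Let $d\ge2$, let Condition S hold, and suppose that some $a_k$ is positive. For almost every $\omega$ there is $\lambda_0$ such that the following hold for every $\varphi$.
\begin{enumerate}
\item The spectrum of $\BA_{\omega,\varphi}$ contains $[\lambda_0,\infty)$. In fact, for every $\lambda\ge\lambda_0$ the equation $\BA_{\omega,\varphi}\psi=\lambda\psi$ has a solution $\psi(x)=e^{i\xi\cdot x}u(\omega x+\varphi)$ with $\xi\in\R^d$ and $0\ne u\in C^\infty(\mathbb T^l;\C^m)$.
\item The spectrum is purely absolutely continuous in $[\lambda_0,\infty)$.
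\end{enumerate}
If some $a_k$ is negative, the same statements hold on a negative semi-axis.
\end{thm}

\begin{rem}
As in \cite{KPS}, the coefficients have finitely many Fourier modes, and the exceptional set of frequencies is not explicit. We make no claim about the exceptional frequencies, or about systems violating Condition S. Variable principal coefficients lead to a different problem, for which see \cite{AGQ}.
\end{rem}

\subsection{Description of the method and plan of the paper}
The fibres of $\BA_{\omega,\varphi}$ are matrices $H(\xi)$ on $\Z^l$. At each scale and energy $E$ we define a semi-algebraic set $\Sigma(E)$ of singular momenta. We need to know that $\Sigma(E)$ is thin, and that its translates by the vectors $n\omega$ do not cover the Fermi surface. Both facts must hold for all $E$ at once.

\subsubsection*{Plan of Part I}
Section \ref{sec:elim} removes bad frequencies. Its first two lemmas are versions of those of Bourgain and Goldstein \cite{BG} and Bourgain \cite{Bbook,B07}; such ideas were brought to the continuum problem in \cite{KPS}. The main additional tool is Lemma \ref{lem:cap}. It shows that a uniformly convex piece of $\Sigma(E)$ mostly avoids the translates of $\Sigma(E)$, with no information on the shape of the other pieces. Curvature serves a similar purpose in \cite{Par,KPS}. Section \ref{sec:reg} defines regular sites by an a priori estimate.

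\subsubsection*{Plan of Part II}
Section \ref{sec:fibres} introduces the scales. In Section \ref{sec:gt} we use the gauge transform, in the manner of \cite{PS,PSh,LMPPS}, to handle the first two scales despite the lack of a small coupling constant. Section \ref{sec:thin} reaches all scales by the Cartan-type argument of \cite{BGS,B07}. In Section \ref{sec:bs} we follow the innermost spin sheet of the Fermi surface, which stays uniformly convex even where sheets touch. Section \ref{sec:ac} deduces absolute continuity from localisation of the fibres, a principle used on the lattice in \cite{BJ}. Section \ref{sec:dirac} treats the examples.

\subsubsection*{Notation}
On $\R^l$ we use the maximum norm, and $\Lambda_N=\{n\in\Z^l:|n|\le N\}$. Lebesgue measure is denoted by $|\cdot|$. Constants $C,c>0$ may change from line to line. \emph{A constant $C$ in an exponent depends only on $d,l,\alpha$.} By adding unused frequencies, we may assume that $l>d$.

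\section*{\textsc{Part I: An abstract elimination scheme}}

\section{Elimination of frequencies}\label{sec:elim}

\subsection{Semi-algebraic sets}
A subset of $\R^k$ has \emph{complexity} $B\ge2$ if it is a Boolean combination of at most $B$ polynomial inequalities of degree at most $B$. The complexity of a map, or of a family of sets, is that of its graph. The dimension $k$ is always bounded in terms of $d,l$. We use the following standard facts; see \cite{BPR}, \cite[Chapter 9]{Bbook} and \cite{Won}.
\begin{enumerate}
\item[(F1)] A first order formula of bounded length turns sets of complexity $B$ into a set of complexity $B^C$. A set of complexity $B$ has at most $B^C$ components, each path connected and of complexity $B^C$. In a family of complexity $B$, a map of complexity $B^C$ selects a point from each non-empty member. For a family of subsets of $\R$, the endpoints of the components are among the values of $B^C$ partially defined functions of complexity $B^C$.
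\item[(F2)] Let $X$ have complexity $B$ and lie in a ball of radius $R$. For $\eta\le R$, the $\eta$-neighbourhood of $\partial X$ has measure at most $B^CR^{k-1}\eta$. Thus $X$ contains a ball of radius $B^{-C}R^{1-k}|X|$. The ball can be chosen so that a given map on $X$ of complexity $B$ is smooth there.
\item[(F3)] If $f:X\to\R$ also has complexity $B$, then $\int_X|\nabla f|\le B^CR^{k-1}\sup|f|$. Indeed, $f$ has at most $B^C$ intervals of monotonicity on any line.
\item[(F4)] Any $s$ sets of complexity $B$ in $\R^k$ generate at most $B^Cs^k$ non-empty atoms.
\end{enumerate}
We call a set \emph{$p$-thin} if it contains no ball of radius $p$. By (F2), a $p$-thin set $X$ as above satisfies $|X|\le B^CR^{k-1}p$.

Let $\Omega\subset(\R^d)^l$ be a closed cube of side at most one, and let $\CI$ be an interval. Below $\omega\in\Omega$ and $E\in\CI$. In Lemmas \ref{lem:steep}, \ref{lem:double} and \ref{lem:cap}, the positive parameters satisfy
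\begin{equation}\label{eq:par}
B,R\le Q,\qquad 1\le L\le Q,\qquad \mu\ge\max\{B^CR/L,\,1/Q\},
\end{equation}
with $C$ large enough.

\begin{lem}\label{lem:steep}
Let $X(\omega)\subset\{t\in\R^d:|t|\le R\}$ be a family of complexity $B$. The set of $\omega$ for which $X(\omega)$ is $Q^{-C}$-thin and contains some $n\omega$ with $n\in\Z^l$, $L\le|n|\le Q$, has measure at most $\mu$.
\end{lem}

\begin{proof}
Let $\epsilon$ be a sufficiently large negative power of $Q$. Replace $X(\omega)$ by the empty set whenever it is not $\epsilon/2$-thin. Let $\Omega'$ consist of those $\omega$ for which there are $t\in\R^d$ and $v\in\R^l$, $L\le|v|\le Q$, with
\[
t+v(\omega'-\omega)\in X(\omega')\qquad\text{whenever }|\omega'-\omega|\le\epsilon.
\]
Apply (F2) to each set $\{\omega:n\omega\in X(\omega)\}$. This shows that the set in the statement lies in $\Omega'$, apart from measure $Q^C\epsilon\le\mu/2$.

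Suppose that $|\Omega'|>\mu/2$, and select $t(\omega),v(\omega)$ by (F1). By (F3), on a semi-algebraic subset of measure $\mu/4$ we have $\|Dt\|\le B^CR/\mu\le L/10$ and $\|Dv\|\le Q^C$. This subset contains a ball of radius $\epsilon$, centred at some $\omega^*$, on which $t,v$ are smooth. On this ball the map
\[
\omega\longmapsto t(\omega)+v(\omega)(\omega^*-\omega)
\]
takes values in $X(\omega^*)$. Choose $i$ with $|v_i(\omega^*)|\ge L$. The derivative of the map in $\omega_i$ differs from $-v_i(\omega^*)I$ by at most $L/10+Q^C\epsilon\le L/4$. Its image therefore contains a ball of radius $\epsilon/2$, a contradiction.
\end{proof}

\subsection{Multiple resonances}

\begin{lem}\label{lem:annulus}
Let $\Sigma(\omega,E)\subset\{|\xi|\le B\}$ be a family of complexity $B$. Put $K=d(d+1)+1$. Let $L_0\ge B^C$ and $L_{k+1}=L_k^b$, where $b=b(d,l)$ is large. The following holds for $\omega$ outside a set of measure $1/L_0$. If $\Sigma(\omega,E)$ is $L_0^{-C}$-thin for every $E$, then for every $\xi\in\R^d$ and every $E$ there is $k\in\{0,\dots,K\}$ such that
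\[
\xi+n\omega\notin\Sigma(\omega,E)\qquad\text{for }L_k\le|n|\le L_k^{l+5}.
\]
\end{lem}

\begin{proof}
Restrict to those $\omega$ for which all $\Sigma(\omega,E)$ are $p$-thin, and put
\[
X_K(\omega)=\bigcup_{E,\ |z|\le B}\big(\Sigma(\omega,E)-z\big)^K\subset(\R^d)^K.
\]
Divide $\R^d$ into cubes of side $2p$. A cube which meets $\Sigma(\omega,E)-z$ meets its boundary, so these cubes have total measure at most $B^Cp$. As $(z,E)$ varies, at most $B^Cp^{-d(d+1)}$ collections of cubes occur, by (F4). Hence $|X_K(\omega)|\le B^Cp$.

Let $\eta=L_K^{-C}$. Define $X_{k-1}(\omega)$ as the set of $(t_1,\dots,t_{k-1})$ whose fibre in $X_k(\omega)$ is not $\eta$-thin. By Fubini's theorem, $X_0(\omega)$ is empty if $p\le L_0^{-C}$.

If the conclusion fails, choose an offending $n_k$ in each of the $K+1$ annuli. Put $m_k=n_k-n_0$. Then $(m_1\omega,\dots,m_K\omega)\in X_K(\omega)$. Take the least $k\ge1$ with $(m_1\omega,\dots,m_k\omega)\in X_k(\omega)$. The fibre over $(m_1\omega,\dots,m_{k-1}\omega)$ is $\eta$-thin and contains $m_k\omega$, where $L_k/2\le|m_k|\le2L_k^{l+5}$. For fixed $m_1,\dots,m_{k-1}$, Lemma \ref{lem:steep} bounds the measure of such $\omega$ by $L_k^{-1/2}$. For large $b$ there are at most $L_k^{1/4}$ choices of these vectors. Summation finishes the proof.
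\end{proof}

\begin{lem}\label{lem:double}
Let $\Sigma(\omega,E)\subset\{|\xi|\le R/2\}$ be a family of complexity $B$. The following holds for $\omega$ outside a set of measure $\mu$. If $\Sigma(\omega,E)$ is $Q^{-C}$-thin for every $E$, then
\[
\Big|\bigcup_E\Sigma(\omega,E)\cap\big(\Sigma(\omega,E)-n\omega\big)\Big|\le1/Q\qquad\text{for }L\le|n|\le Q.
\]
\end{lem}

\begin{proof}
Let $D(t)$ be this union with $t$ in place of $n\omega$. Choose $\eta=Q^{-C}$ so that $|D(t)|\le1/Q$ whenever $D(t)$ is $\eta$-thin. By Lemma \ref{lem:steep}, it suffices to show that the remaining $t$ form a $Q^{-C}$-thin set.

If they do not, the pairs $(\xi,\xi')$ which lie in a common $\Sigma(\omega,E)$ have measure at least $Q^{-C}$. By (F1) and (F2), a common energy $E(\xi,\xi')$ can then be chosen continuously on a product $O\times O'$ of closed balls of radius $Q^{-C}$. If the intervals $E(\xi,O')$, $\xi\in O$, have a common point $E$, then $O\subset\Sigma(\omega,E)$. Otherwise two of them are separated by a number $E$. This number is a value of $E(\cdot,\xi')$ for every $\xi'\in O'$, so $O'\subset\Sigma(\omega,E)$. Both cases contradict thinness.
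\end{proof}

\subsection{Convex caps}
Fix a unit vector $\nu$ and write $\xi=(x,y)$ for $\xi=x\nu+y$, $y\perp\nu$. A \emph{$Q$-cap} is the graph $\{(g(y),y):y\in Y\}$ over a closed ball $Y\subset\nu^\perp$, where $g$ is $1$-Lipschitz and of complexity $Q$, and $g+|y|^2/Q$ is concave.

\begin{lem}\label{lem:cap}
Let $d\ge2$, and let $\Sigma(\omega,E)\subset\{|\xi|\le Q\}$ be a family of complexity $B$. The following holds for $\omega$ outside a set of measure $\mu$, and for all $E$. Suppose that $\Sigma(\omega,E)$ is $Q^{-C}$-thin and contains a $Q$-cap, the graph of $g$ over $Y$. If $L\le|n|\le Q$ and $|n\omega|\le R$, then
\begin{equation}\label{eq:cap}
\big|\{y\in Y:(g(y),y)+n\omega\in\Sigma(\omega,E)\}\big|\le1/Q.
\end{equation}
\end{lem}

\begin{proof}
Choose $\eta\gg s\gg\epsilon\gg p$, each a sufficiently large negative power of $Q$ in terms of the preceding ones. Here $p$ is the required thinness. Write $\Sigma^\epsilon=\Sigma+[-\epsilon,\epsilon]\nu$. Let $\psi_i(\omega,E,y)$, $i\le B^C$, be the endpoint functions from (F1) for the sets $\{x:(x,y)\in\Sigma(\omega,E)\}$. Put
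\[
\mathcal A(E,i,y_0,\eta)=\{t:(\psi_i(\omega,E,y),y)+t\in\Sigma^\epsilon(\omega,E)\text{ whenever }|y-y_0|\le\eta\},
\]
this set being empty unless $\psi_i$ is defined on the whole ball. Call $t$ \emph{rigid} if $|t|\le R$ and, for some $(E,i,y_0)$,
\begin{itemize}
\item $t\in\mathcal A(E,i,y_0,2\eta)$;
\item some sphere centred at $t$, of radius in $(0,s]$, misses $\mathcal A(E,i,y_0,\eta)$.
\end{itemize}
The rigid vectors form a family $X(\omega)$ of complexity $B^C$.

\emph{Step 1: $X(\omega)$ is thin.} Suppose that it contains a ball of radius $\tau$, and select $(E,i,y_0)$ as functions of $t$. By pigeonholing and (F2), there is a ball of radius $\tau'=\tau(\eta/Q)^C$ on which $i$ is constant, $y_0$ varies by at most $\eta$, and $E$ is smooth. We may also arrange that $E$ is either constant or free of critical points there. Since $d\ge2$, the level set of $E$ through the centre $t$ connects $t$ to the boundary. This level set lies in $\mathcal A(E(t),i,y_0(t),\eta)$. Rigidity gives $\tau'\le s$, so $\tau\le s(Q/\eta)^C$.

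By Lemma \ref{lem:steep}, outside a set of measure $\mu$ no $n\omega$ with $L\le|n|\le Q$ is rigid.

\emph{Step 2: if \eqref{eq:cap} fails, then $n\omega$ is rigid.} We have $|\Sigma|\le Q^Cp$. Hence the vertical fibres of $\Sigma$ have length at most $\epsilon$ outside a set of $y$ of measure $1/(2Q)$. By pigeonholing and (F2), there are $i,y_0$ such that, for $|y-y_0|\le2\eta$,
\[
y\in Y,\qquad|g(y)-\psi_i(\omega,E,y)|\le\epsilon,\qquad(g(y),y)+n\omega\in\Sigma.
\]
Thus $n\omega\in\mathcal A(E,i,y_0,2\eta)$.

Consider a path in $\mathcal A=\mathcal A(E,i,y_0,\eta)$ from $t^0$ to $t^1$ which stays within distance $\tau=|t^1-t^0|\le\eta/10$ of $t^0$. Write $t=(t_x,t_y)$. For $|z-y_0-t^0_y|\le\eta/2$, the fibre of $\Sigma^{2\epsilon}$ over $z$ contains $g(z-t_y)+t_x$ for all $t$ on the path. Its length is therefore at least $|\phi(z)|$, where
\[
\phi(z)=g(z-t_y^1)+t_x^1-g(z-t_y^0)-t_x^0.
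\]
If $|t^1_y-t^0_y|\le\tau/3$, then $|\phi|\ge\tau/3$. Otherwise, concavity makes $\phi$ monotone in the direction $t_y^1-t_y^0$, with slope at least $c\tau/Q$. In either case
\[
c\tau\eta^d/Q\le|\Sigma^{2\epsilon}|\le Q^C\epsilon.
\]
The sum of the diameters of the components of $\mathcal A$ is thus at most $Q^C\eta^{-d}\epsilon<s$. So some sphere about $n\omega$ of radius at most $s$ misses $\mathcal A$.
\end{proof}

\section{Regular sites}\label{sec:reg}

Let $T$ be a Hermitian matrix indexed by $\Z^l$, with $m\times m$ entries. It has \emph{range} $N$ if $T_{nn'}=0$ for $|n-n'|>N$. We write $T_X$ for its compression to $X$, $\|u\|_X$ for the $\ell^2(X)$ norm, and $e_n$ for the embedding of $\C^m$ at the site $n$. In this section $N$ is large and $0<\delta\le N^{-l}$.

\begin{defi}
Let $T$ have range $N$. A site $n$ is \emph{$(N,\delta)$-regular} for $T$ if, for every sequence $u$,
\begin{equation}\label{eq:reg}
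|u_n|^2\le\delta^{-2}\|Tu\|^2_{n+\Lambda_N}+N^{-2l}\|u\|^2_{n+\Lambda_{2N}}.
\end{equation}
It is \emph{nearly $(N,\delta)$-regular} if it is regular for some $T'$ with $\|(T-T')_{n+\Lambda_{2N}}\|\le\delta^2$.
\end{defi}

At a nearly regular site, \eqref{eq:reg} holds with the two terms on the right multiplied by $2$ and $3$. By duality, $n$ is regular if there is a map $W:\C^m\to\ell^2(n+\Lambda_N)$ with
\begin{equation}\label{eq:param}
\|W\|\le(2\delta)^{-1},\qquad\|TW-e_n\|\le N^{-l}/2.
\end{equation}

\begin{lem}\label{lem:apriori}
{\rm(a)} If all sites of $n+\Lambda_D$ are nearly $(N,\delta)$-regular, then
\[
|u_n|\le\delta^{-2}\|Tu\|_{n+\Lambda_{D+N}}+e^{-D/N}\|u\|_{n+\Lambda_{D+2N}}.
\]
{\rm(b)} Let $N_{i+1}\ge2N_i$, $\delta_{i+1}\le\delta_i$, $R\ge4N_j$ and $X\subset\Lambda_{R/2}$. If each site of $X$ is nearly $(N_i,\delta_i)$-regular for some $i\le j$, then
\[
\|(T_{\Lambda_R}\pm i\one_{\Lambda_R\setminus X})^{-1}\|\le\delta_j^{-5}.
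\]
\end{lem}

\begin{proof}
For (a), put $X=n+\Lambda_D$ and $w_k=e^{-|k-n|/N}$. Multiply the inequality at $k$ by $w_k^2$ and sum over $k\in X$. Since $3e^4N^{-2l}\#\Lambda_{2N}\le1/2$, the part of the last term coming from $X$ can be absorbed. We obtain
\[
\|wu\|_X\le\delta^{-2}\|wTu\|_{X+\Lambda_N}+\|wu\|_{(X+\Lambda_{2N})\setminus X},
\]
which gives (a).

For (b), the same summation with $w=1$ works for mixed scales, because $\sum_iN_i^{-l}$ is small. If $(T_{\Lambda_R}\pm i\one_{\Lambda_R\setminus X})u=f$, it gives $\|u\|\le C\delta_j^{-2}(\|f\|+\|u\|_{\Lambda_R\setminus X})$. Taking the imaginary part of $\langle f,u\rangle$ gives $\|u\|_{\Lambda_R\setminus X}^2\le\|f\|\|u\|$. Hence $\|u\|\le C\delta_j^{-4}\|f\|$.
\end{proof}

\section*{\textsc{Part II: Applications to elliptic systems}}

\section{Fibre operators and scales}\label{sec:fibres}

Replacing $\BA$ by $-\BA$ exchanges the two semi-axes, so we consider positive energies and assume that $a_1>0$. Let $\rho$ be a large power of $2$. We study the energies $\lambda=\rho^{\alpha-1}E$ with $E\in\CI=(\rho,4^\alpha\rho)$. On sums $e^{i\xi\cdot x}\sum_nu_ne^{in\cdot(\omega x+\varphi)}$, the operator $\rho^{1-\alpha}\BA_{\omega,\varphi}$ acts through the matrix $H(\xi)=H_0(\xi)+\mathbf B(\xi)$, where
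\[
H(\xi)_{nn'}=\rho^{1-\alpha}\Big(\mathbf a_0(\xi+n\omega)\delta_{nn'}+b_{n-n'}\big(\xi+\tfrac12(n+n')\omega,\omega\big)\Big).
\]
This matrix has bounded range. It defines a self-adjoint operator, since $\mathbf B$ is infinitesimally $H_0$-bounded. It is \emph{covariant}: replacing $\xi$ by $\xi+n\omega$ shifts the indices by $n$. Put $T(\xi)=H(\xi)-E$ and $h_k(\xi)=a_k\rho^{1-\alpha}|\xi|^\alpha$.

We choose large integers $\varkappa$, $J$ and $M$, in this order, and set
\[
N_j=\rho^{\varkappa^j},\quad R_j=N_{j+1},\quad p_0=N_4^{-J},\quad p_{j+1}=\delta_j^{7d},\quad
\delta_j=\begin{cases}p_j^2,&j\le1,\\ e^{-N_j},&j\ge2.\end{cases}
\]
The integer $M$ is such that $\rho^{-M}\le\delta_1^{10}$. For large $\rho$,
\begin{equation}\label{eq:scales}
e^{-N_j}\le\delta_j\le p_j\le N_{j+2}^{-J}.
\end{equation}
Below, requirements of the form $N_{j+1}\ge N_j^C$ are met by the choice of $\varkappa$. Requirements of thinness are met by the choice of $J$.

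We say \emph{$j$-regular} for $(N_j,\delta_j)$-regular. Let $\Sigma_j(E)=\Sigma_j(\omega,E)$ be the set of $\xi$ for which the origin is not $j$-regular for $T(\xi)$. By covariance, $n$ is $j$-regular exactly when $\xi+n\omega\notin\Sigma_j(E)$. Inequality \eqref{eq:reg} says that a Hermitian matrix with polynomial entries is non-negative. This is a sign condition on the coefficients of its characteristic polynomial. Thus $\Sigma_j$ and
\[
\widehat\Sigma_j(E)=\bigcup_{|n|\le N_j^3}\big(\Sigma_j(E)-n\omega\big)
\]
are families of complexity $N_j^C$. Lemma \ref{lem:apriori}(a), applied at each site of $\Lambda_{N_j}$, gives the implication
\begin{equation}\label{eq:conc}
\|u\|\le\delta_j^{-6},\quad\|T(\xi)u\|\le\delta_j^3,\quad\|u\|_{\Lambda_{N_j}}\ge\tfrac12\quad\Longrightarrow\quad\xi\in\widehat\Sigma_j(E).
\end{equation}

Let $\CS_q=\{\rho/(qC_0)\le|\xi|\le qC_0\rho\}$, where $C_0$ is so large that all spheres $\{h_k=E\}$, $E\in\CI$, lie in $\CS_{1/2}$. If $\xi\notin\CS_1$, then on any fixed box both $(H_0-E)^{-1}$ and $\mathbf B(H_0-E)^{-1}$ are $O((\rho+|\xi|)^{-1})$. A truncated Neumann series gives $W$ of bounded support with $TW=e_0+O((\rho+|\xi|)^{-M})$. By \eqref{eq:param},
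\begin{equation}\label{eq:ell}
\Sigma_0(E),\Sigma_1(E)\subset\CS_1,\qquad\Sigma_j(E)\subset\{|\xi|\le C_0N_j\}.
\end{equation}

\section{Gauge transform}\label{sec:gt}

\subsection{Reduction to resonant form}
Let $S^\gamma$ denote the covariant matrices $Y(\xi)$ of bounded range whose symbols $y_n(\xi)=Y(\xi)_{n0}$ are supported in $\CS_5$ and satisfy $|\partial^\beta y_n|\le C_\beta\rho^{\gamma-|\beta|}$. We have $S^\gamma S^{\gamma'}\subset S^{\gamma+\gamma'}$. Modulo $S^{\gamma+\gamma'-1}$, the symbol of a product is the convolution in $n$ of the symbols.

Call $Y$ \emph{block diagonal} if it commutes with every $P_k=\operatorname{diag}_n\Pi_k(\xi+n\omega)$. Call a block diagonal $Z\in S^0$ \emph{central} if its symbols are, modulo $S^{-1}$, combinations of the $\Pi_k(\xi)$ with scalar coefficients. The product rule gives
\begin{equation}\label{eq:central}
[Z,Y]\in S^{\gamma-1}\qquad\text{if $Z$ is central and $Y\in S^\gamma$ is block diagonal.}
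\end{equation}

\begin{prop}\label{prop:gt}
For every $\varepsilon>0$ there are a covariant unitary matrix $U(\xi)$ and a Hermitian matrix $\widetilde H=H_0+Z$ with the following properties.
\begin{enumerate}
\item $|\partial^\beta U(\xi)_{nn'}|\le C_\beta\rho^{-|\beta|}e^{-|n-n'|}$.
\item $Z$ is central, and its range $r_M$ does not depend on $\varepsilon$, $\rho$ or $\omega$.
\item The symbol $z_n(\xi)$ vanishes unless $|n\omega\cdot\xi|\le\varepsilon\rho$.
\item $\|(HU-U\widetilde H)u\|\le C\rho^{-M}\|u\|$ if $u$ is supported in $\{n:\xi+n\omega\in\CS_2\}$.
\item On the set of $\xi\in\CS_2$ with $|n\omega\cdot\xi|\ge2\varepsilon\rho$ for all $0<|n|\le r_M$, the function $z_0$ of $(\xi,\omega)$ has complexity bounded independently of $\rho$.
\end{enumerate}
The estimates are locally uniform in $\omega$.
\end{prop}

\begin{proof}
Multiply the $n$-th symbol of $\mathbf B$ by a smooth cut-off in $|\xi+n\omega/2|/\rho$, equal to one on $\CS_3$ and supported in $\CS_4$. Then $\mathbf B\in S^0$. Once (1) is known, this changes (4) only by an exponentially small amount. We conjugate by a bounded number of matrices $e^{i\Psi}$ with $\Psi=\Psi^*\in S^0$. Their product satisfies (1), by the exponential series and the bounded range of $\Psi$.

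First suppose that the part $Y$ of the perturbation which couples different blocks lies in $S^{-s}$, $s\ge0$. For $k\ne k'$ we have $|h_k(\xi+n\omega)-h_{k'}(\xi)|\ge c\rho$. Hence $i[H_0,\Psi]+Y=0$ has a Hermitian solution $\Psi\in S^{-s-1}$. Conjugation removes $Y$ and creates only terms in $S^{-s-1}$. After $M$ steps the perturbation is block diagonal up to $O(\rho^{-M})$. It equals $\sum P_k\mathbf BP_k$ modulo $S^{-1}$, so it is central by Condition S.

Next write the operator as $H_0+Z+Y$, where $Z$ is central and satisfies (3), and $Y\in S^{-s}$ is block diagonal. Initially $Z=0$, $s=0$ and $Y$ is central. Let $\chi$ be smooth, real and even, supported in $[-\frac12,\frac12]$, and equal to one near zero. Define the resonant part $Y'$ by multiplying $y_n$ by
\[
\chi\big(n\omega\cdot(\xi+n\omega/2)/(\varepsilon\rho)\big).
\]
Since $|\xi+n\omega|^2-|\xi|^2=2n\omega\cdot(\xi+n\omega/2)$, the difference $h_k(\xi+n\omega)-h_k(\xi)$ is a symbol of order zero which is bounded away from zero on the support of $y_n-y_n'$. So we can solve $i[H_0,\Psi]+Y-Y'=0$ with a block diagonal $\Psi\in S^{-s}$, which is central if $s=0$. Conjugation gives $H_0+(Z+Y')$ plus block diagonal terms in $S^{-s-1}$. Here we use \eqref{eq:central} for $[Z,\Psi]$, and also for the commutators with $Y$ and $Y'$ when $s=0$.

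In both stages each further commutator with $\Psi$ gains at least one order. Taylor's formula and unitarity therefore let us truncate every expansion with a remainder of norm $O(\rho^{-M})$. After $M$ steps we obtain (2)--(4). On the set in (5) all the cut-offs equal zero or one. There $z_0$ is obtained from $\xi$, $\omega$ and finitely many $|\xi+n\omega|$ by boundedly many arithmetic operations.
\end{proof}

\subsection{Resonant clusters}
Consider those $\omega$ for which
\begin{equation}\label{eq:generic}
\det(n_1\omega,\dots,n_d\omega)\ne0\quad\text{for all linearly independent }n_1,\dots,n_d\in\Lambda_{r_M}.
\end{equation}
They form an open set of full measure. For a unit vector $\nu$, let $\CK_\theta$ be the set of $\xi\in\CS_2$ at angle at most $\theta$ from $\nu$ or $-\nu$. The set \eqref{eq:generic} is a countable union of closed cubes $\Omega$, for each of which there are $\nu$ and a small $\theta>0$ with
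\[
|n\omega\cdot\xi|\ge c\rho\qquad(\omega\in\Omega,\ \xi\in\CK_{4\theta},\ 0<|n|\le r_M).
\]
Fix one such cube. For small $\varepsilon$, a site $n$ with $\xi+n\omega\in\CK_{4\theta}$ is coupled by $\widetilde H(\xi)$ to no other site. Its diagonal entry is $\widetilde h(\xi+n\omega)$, where $\widetilde h=\rho^{1-\alpha}\mathbf a_0+z_0$.

A \emph{cluster} is a connected component of the graph on $\Z^l$ formed by the non-zero entries of $\widetilde H(\xi)$. The next argument follows the geometry of resonant zones in \cite{Par,PSh}.

\begin{lem}\label{lem:cluster}
If $\varepsilon$ is small and $\rho$ is large, a cluster which contains a site $n$ with $\xi+n\omega\in\CS_2$ has diameter at most $C\varepsilon\rho$. The constant does not depend on $\varepsilon$.
\end{lem}

\begin{proof}
A path in a cluster gives a chain of momenta $\zeta_{i+1}=\zeta_i+m_i\omega$, where $m_i\in\Lambda_{r_M}$ and $|m_i\omega\cdot\zeta_i|\le\varepsilon\rho$. Its rank is the dimension of the span $\mathfrak V$ of the steps $m_i\omega$. We prove by induction on the rank that every $\zeta_i$ has projection $O(\varepsilon\rho)$ on $\mathfrak V$. This implies that the chain has diameter $O(\varepsilon\rho)$.

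Rank zero is trivial. Given $\zeta_i$, take a minimal subchain of the same rank containing it. Removing a suitable end step lowers the rank, so this subchain has diameter $O(\varepsilon\rho)$. Thus $|v\cdot\zeta_i|\le C\varepsilon\rho$ for each of its steps $v$. These steps contain a basis of $\mathfrak V$, whose Gram determinant is bounded below by \eqref{eq:generic} and compactness of $\Omega$. This proves the claim.

A chain which meets $\CS_2$ therefore has rank less than $d$. By \eqref{eq:generic}, the $m_i$ span a space of dimension less than $d$, on which $|n|\le C|n\omega|$. The lemma follows.
\end{proof}

Fix $c_1>0$ small in terms of $\theta$, $C_0$ and $\Omega$, and put $\Lambda_*=\Lambda_{c_1\rho}$. Then fix $\varepsilon$ so that the diameters in Lemma \ref{lem:cluster} are at most $c_1\rho/4$.

\begin{lem}\label{lem:initial}
Let $j\in\{0,1\}$, and consider $\xi$ within bounded distance of $\CS_1$.
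\begin{enumerate}
\item If $\dist(E,\spec\widetilde H_{\Lambda_*}(\xi))>\rho\delta_j$, then the origin is $j$-regular for $T(\xi)$.
\item On a curve of bounded length whose unit tangent $e$ satisfies $e\cdot\xi\ge\theta|\xi|/2$, the hypothesis of {\rm(1)} fails on a set of length at most $C\rho^{l+1}\delta_j$.
\end{enumerate}
In particular, $\Sigma_j(E)$ is $p_j$-thin for all $\omega\in\Omega$ and $E\in\CI$.
\end{lem}

\begin{proof}
Let $X\subset\Lambda_{c_1\rho/2}$ be the union of the clusters meeting $\Lambda_{c_1\rho/4}$. The space $\ell^2(X)$ reduces both $\widetilde H$ and $\widetilde H_{\Lambda_*}$. By Proposition \ref{prop:gt},
\[
W=\one_{\Lambda_*}U(\widetilde H_X-E)^{-1}\one_XU^*e_0
\]
satisfies $\|W\|\le(\rho\delta_j)^{-1}$ and $TW=e_0+O(\rho^{-M}\delta_j^{-1})$. Now \eqref{eq:param} gives (1).

For (2), choose local orthonormal frames for the ranges of the $\Pi_k$, smooth and homogeneous of degree zero. In these frames the $k$-th block of $\widetilde H_{\Lambda_*}$ has derivative $\operatorname{diag}_n\partial_eh_k(\xi+n\omega)+O(\rho^{-1})$. This is definite and bounded away from zero. So each of the $O(\rho^l)$ eigenvalues moves monotonically with speed at least $c$.

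The last assertion follows from \eqref{eq:ell} and from (2) on radial segments, since $\delta_j=p_j^2$.
\end{proof}

\section{Singular sets at all scales}\label{sec:thin}

\begin{prop}\label{prop:thin}
For $\omega\in\Omega$ outside a set of measure $C/\rho$, the set $\Sigma_j(E)$ is $p_j$-thin for all $j\ge0$ and $E\in\CI$. Consequently $|\widehat\Sigma_j(E)|\le N_j^Cp_j$.
\end{prop}

\begin{proof}
Suppose that the claim holds at scales $j-1$ and $j$, where $j\ge1$. Apply Lemma \ref{lem:annulus} to $\Sigma_{j-1}$ with $L_0=N_j^C$. This removes measure at most $1/N_j$. The choice of $\varkappa$ ensures that $L_K^{l+5}\le N_{j+1}$. Given $\xi_0\in\Sigma_{j+1}(E)$, we find a point outside $\Sigma_{j+1}(E)$ within distance $p_{j+1}/2$ of it.

There is $L=L_k$ such that, with $R=L^{l+5}$, all sites $L\le|n|\le R$ are $(j-1)$-regular at $\xi_0$. Put
\[
P=\one_{\Lambda_L},\qquad T^\flat=T_{\Lambda_R}+i\one_{\Lambda_R\setminus\Lambda_{R/2}},\qquad T^\sharp=T^\flat+iP,\qquad r=\delta_{j-1}^6.
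\]
Lemma \ref{lem:apriori}(b) gives $\|T^\sharp(\xi_0)^{-1}\|\le\delta_{j-1}^{-5}$. Near $\xi_0$ we have $\|\nabla T^\sharp\|\le N_{j+1}^C$. By \eqref{eq:scales}, the bound persists, up to a factor $2$, on the complex ball $|\xi-\xi_0|\le2r$. On this ball
\[
f=\det T^\flat/\det T^\sharp=\det\big(I-iP(T^\sharp)^{-1}P\big)
\]
is holomorphic. The last determinant has size $O(L^l)$, so $|f|\le e^{L^{l+1}}$.

The translates $\Sigma_j(E)-n\omega$, $n\in\Lambda_R$, have total measure at most $N_{j+1}^Cp_j\ll r^d$. Hence there is a real $\xi_1\ne\xi_0$ within distance $r$ of $\xi_0$ at which all sites of $\Lambda_R$ are $j$-regular. There $\|(T^\flat)^{-1}\|\le\delta_j^{-5}$. Since $1/f=\det(I+iP(T^\flat)^{-1}P)$, we get $|f(\xi_1)|\ge e^{-L^{l+1}}$.

Consider the disc of radius $2r$ about $\xi_0$ in the complex line through $\xi_1$. Its real segment $|\xi-\xi_0|\le p_{j+1}/2$ has harmonic measure at least $c/\log(1/p_{j+1})\ge c/N_j$ at $\xi_1$. The two constants theorem gives a point $\xi$ of this segment with $|f(\xi)|\ge e^{-L^{l+2}}$. Cramer's rule for $I-iP(T^\sharp)^{-1}P$ and the resolvent identity then give
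\[
\|T^\flat(\xi)^{-1}\|\le e^{L^{l+3}}.
\]

Apply this bound to $\one_{\Lambda_{R/4}}u$, for an arbitrary sequence $u$. The truncation error involves only sites within bounded distance of $\{|n|=R/4\}$. The annulus is nearly $(j-1)$-regular at $\xi$, so Lemma \ref{lem:apriori}(a) applies to these sites with $D=R/8$. Therefore
\[
|u_0|\le e^{L^{l+3}}N_{j+1}^C\Big(\delta_{j-1}^{-2}\|T(\xi)u\|_{\Lambda_R}+e^{-R/(8N_{j-1})}\|u\|_{\Lambda_R}\Big).
\]
As $R/(8N_{j-1})\ge L^{l+4}$ and $\delta_{j+1}=e^{-N_{j+1}}$, the origin is $(j+1)$-regular at $\xi$. This completes the induction. The bound on the measure follows from (F2).
\end{proof}

From now on $\omega$ satisfies the conclusion of Proposition \ref{prop:thin}. We apply Lemmas \ref{lem:double} and \ref{lem:cap} to each $\widehat\Sigma_j$, with
\begin{equation}\label{eq:choice}
B=R=N_j^C,\qquad L=R_j,\qquad Q=R_{j+1}^{l+1},\qquad\mu=1/N_j.
\end{equation}
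Condition \eqref{eq:par} holds by the choice of $\varkappa$, and the thinness hypotheses hold by \eqref{eq:scales}. We remove the corresponding sets of frequencies, whose total measure is at most $C/\rho$.

\section{The Bethe--Sommerfeld property}\label{sec:bs}

\subsection{The innermost sheet}
On the half of $\CK_{4\theta}$ around $\nu$, choose a smooth orthonormal frame $\Phi(\xi):\C^{m_1}\to\C^m$ for the range of $\Pi_1$, homogeneous of degree zero. Put
\[
\sh(\xi)=\Phi^*(\widetilde h-E)\Phi=(h_1-E)I+\mathsf b(\xi).
\]
Then $|\partial^\beta\mathsf b|\le C\rho^{-|\beta|}$, and $\mathsf b$ is scalar up to $O(\rho^{-1})$. Let $\Gamma_*$ be the surface on which the largest eigenvalue of $\sh$ vanishes. On it $\sh=O(\rho^{-1})$.

\begin{lem}\label{lem:convex}
Let $\sM$ be a Hermitian matrix function with $\|\sM-\sh\|_{C^2}\le\rho^{-2}$ on an open set. Its largest eigenvalue increases in $x$ with speed at least $c$. If this eigenvalue vanishes on the graph of a continuous function $g$ over a ball, then $g$ is $1$-Lipschitz and $g+|y|^2/\rho^2$ is concave.
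\end{lem}

\begin{proof}
For a unit vector $v$, the function $\phi_v=\langle\sM v,v\rangle$ satisfies $\nabla\phi_v=\nabla h_1+O(\rho^{-1})$ and $\nabla^2\phi_v=\nabla^2h_1+O(\rho^{-2})$. This gives the first claim. At a point of the graph take $v\in\ker\sM$. Near this point, the zero set of $\phi_v$ is the graph of a function $g_v$ with $|\nabla g_v|<1$ and $\nabla^2g_v\le-c/\rho$. Since $\phi_v\le0$ on the graph of $g$, the function $g_v$ touches $g$ from above. This holds at every point, which proves the second claim.
\end{proof}

We next separate the states on this sheet from all others by a finite rank perturbation.

\begin{lem}\label{lem:first}
After removing a set of frequencies of measure $\rho^{-1/4}$, the following holds for every $E\in\CI$. There are a ball $Y_0\subset\nu^\perp$ of radius at least $R_0^{-C}$, and a polynomial map $\iota(\xi):\C^{m_1}\to\ell^2(\Lambda_{\sqrt\rho})$ of degree at most $M$, with these properties. On the part of $\Gamma_*$ over $Y_0$, all sites of $\Lambda_{R_0}$ are $0$-regular for
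\[
\CT(\xi)=T(\xi)+\iota(\xi)\iota(\xi)^*.
\]
Within unit distance of this part,
\begin{equation}\label{eq:iota}
\iota^*\iota=I+O(\rho^{-M}),\qquad T\iota=\iota\sh+O(\rho^{-M}).
\end{equation}
\end{lem}

\begin{proof}
\emph{Choice of a patch.} For $a_k>0$, let $\rho_k$ be the radius of the sphere $\{h_k=E\}$. In $\CK_{4\theta}$, each ordered eigenvalue of the $k$-th block of $\widetilde h$ increases along rays with speed at least $c$. It equals $E$ on the zero set of a function
\[
F(\zeta)=|\zeta|-\rho_k-\sigma(\zeta/|\zeta|),
\]
where $\sigma$ is uniformly bounded and Lipschitz. The eigenvalue can be within $\rho\delta_0$ of $E$ only if $|F|\le C\rho\delta_0$. Denote by $F_*,\sigma_*$ the functions belonging to $\Gamma_*$. For $k=1$ we have $\rho(\sigma-\sigma_*)=O(1)$ near $\nu$.

All these functions have bounded complexity. Apply (F3) twice, and then (F2). We find a small $\theta_*>0$, independent of $\rho,\omega,E$, and a unit vector $\nu_*$ within angle $\theta$ of $\nu$, with the following property. All $\sigma$ are bounded in $C^2$ within angle $3\theta_*$ of $\pm\nu_*$, and the functions $\rho(\sigma-\sigma_*)$ for $k=1$ are bounded in $C^2$ within angle $3\theta_*$ of $\nu_*$.

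Let $\xi_*\in\Gamma_*$ have direction $\nu_*$, and let $Y$ be the unit ball in $\nu^\perp$ about its projection. Let $\xi(y)$ be the point of $\Gamma_*$ over $y\in Y$. The tangent planes of this patch are within $O(\rho^{-1})$ of $\nu_*^\perp$. Define $\iota$ as the Taylor polynomial of degree $M$ of $\one_{\Lambda_{\sqrt\rho}}Ue_0\Phi$ at $\xi_*$. Proposition \ref{prop:gt} gives \eqref{eq:iota}, and also
\begin{equation}\label{eq:rank}
\iota\iota^*=Ue_0\Pi_1e_0^*U^*+O(\rho^{-M}).
\end{equation}

\emph{Translates outside the cone.} Let $t=n\omega$ with $|n|\le R_0$ and $\zeta=\xi_*+t\in\CS_1\setminus\CK_{2\theta}$. There is a unit vector $e\perp\nu_*$ with $e\cdot\zeta\ge|\zeta|\sin\theta$. Foliate $Y$ by parallel lines whose lifts to $\Gamma_*$ have direction $e+O(\rho^{-1})$. By Lemma \ref{lem:initial}(2), the hypothesis of Lemma \ref{lem:initial}(1), with $j=0$, holds at $\xi(y)+t$ outside a set of $y$ of measure $C\rho^{l+1}\delta_0$.

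\emph{Translates inside the cone.} Let $t=n\omega$ with $0<|n|\le2R_0$ and $\zeta=\xi_*+t\in\CK_{3\theta}$. We claim that
\begin{equation}\label{eq:nonres}
\dist\big(E,\spec\widetilde h(\xi(y)+t)\big)>\rho\delta_0
\end{equation}
outside a set of $y$ of measure $R_0^{-l-1}$. Fix one of the functions $F$ and put $\phi(y)=F(\xi(y)+t)$. We may assume that $|\phi|\le1/\rho$ somewhere in $Y$. Dots denote derivatives along lines in $Y$. There are four cases.
\begin{enumerate}
\item The angle between $\zeta$ and $\pm\nu_*$ is at least $\theta_*$. Then $\dot\phi\ge c$ on suitable parallel lines, as above.
\item The angle is less than $\theta_*$, and either $\zeta$ is on the side of $-\nu_*$ or $k\ne1$. Differentiating $F_*(\xi(y))=0$ twice, we obtain
\[
\ddot\phi=|\dot\xi|^2\big(\rho_k^{-1}\mp\rho_1^{-1}+O(\theta_*/\rho)\big),
\]
where the upper sign corresponds to the side of $\nu_*$. Hence $|\ddot\phi|\ge c/\rho$.
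\item The point $\zeta$ is within angle $\theta_*$ of $\nu_*$, $k=1$, and $|t|\ge\rho^{-1/2}$. Since $F-F_*=O(\rho^{-1})$, the assumption on $\phi$ implies $|t\cdot\nu_*|\le C\theta_*|t|$. Choose the lines so that $\dot\xi$ is within $O(\rho^{-1})$ of the normalised projection of $t$ on $\nu_*^\perp$. Using $\nabla(F-F_*)=O(\rho^{-2})$, we get
\[
\dot\phi=\big(\nabla F_*(\xi+t)-\nabla F_*(\xi)\big)\cdot\dot\xi+O(\rho^{-2})\ge c|t|/\rho\ge c\rho^{-3/2}.
\]
\item $|t|<\rho^{-1/2}$. The sets $\{\zeta\in\CK_{4\theta}:\dist(E,\spec\widetilde h(\zeta))\le\rho\delta_0\}$ form a family of bounded complexity. They are $C\rho\delta_0$-thin and contain $\Gamma_*$. Apply Lemma \ref{lem:cap} to this family with $R=\rho^{-1/2}$, $L=1$, $\mu=\rho^{-1/4}$ and $Q=R_0^{l+1}$. By Lemma \ref{lem:convex}, this proves the claim directly.
\end{enumerate}
In the first three cases, the set $\{|\phi|\le C\rho\delta_0\}$ has measure at most $\rho^C\delta_0^{1/2}$. The claim follows.

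\emph{Conclusion.} The sets of $y$ removed above have total measure $O(1/R_0)$. For the remaining $y$, repeat the proof of Lemma \ref{lem:initial}(1) at each $n\in\Lambda_{R_0}$ with $\xi_*+n\omega\in\CS_1$. By \eqref{eq:rank}, it applies to $\CT$, with $\widetilde H+e_0\Pi_1e_0^*$ in place of $\widetilde H$.

If $\xi_*+n\omega\in\CK_{2\theta}$, this matrix is diagonal on $n+\Lambda_*$. Its entries away from the origin are controlled by \eqref{eq:nonres}, and at the origin the block $\sh$ has become the invertible matrix $I+\sh$. If $\xi_*+n\omega\notin\CK_{2\theta}$, the box misses the origin and we use the estimate outside the cone. The sites with $\xi_*+n\omega\notin\CS_1$ are far from $\Lambda_{\sqrt\rho}$, and are regular by the Neumann series.

Thus all sites of $\Lambda_{R_0}$ are $0$-regular for $\CT(\xi(y))$ for at least half of $Y$. This property defines a set of complexity $R_0^C$, which contains the required ball by (F2).
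\end{proof}

\subsection{Induction on scales}
Fix $\omega$ and $E$. Wherever the inverses exist, put
\[
\CT_j^\pm=\CT_{\Lambda_{R_j}}\pm i\one_{\Lambda_{R_j}\setminus\Lambda_{R_j/2}},\qquad
W_j=\tfrac12\sum_\pm\one_{\Lambda_{R_j/4}}(\CT_j^\pm)^{-1}\iota,
\]
\[
\sG_j=\iota^*W_j,\qquad\sM_j=\sG_j^{-1}-I.
\]
The matrices $\sG_j,\sM_j$ are Hermitian, and are rational in $\xi$ of degree at most $R_j^C$. Write $\epsilon_j=e^{-\sqrt{R_j}}$. By \eqref{eq:scales}, this is smaller than any fixed power of $\delta_j$.

\begin{prop}\label{prop:caps}
There are nested balls $Y_j$ of radius at least $R_j^{-C}$, and $R_j^C$-caps $\Gamma_j$ over them, such that the following hold in the $\delta_j^4$-neighbourhood of $\Gamma_j$.
\begin{enumerate}
\item The sites of $\Lambda_{R_0}$ are nearly $0$-regular for $\CT$. For $0\le i<j$, the sites with $R_i<|n|\le R_{i+1}$ are nearly $i$-regular for $\CT$.
\item $\|\sM_j-\sh\|_{C^2}\le(1-2^{-j-1})\rho^{-2}$, and the largest eigenvalue of $\sM_j$ vanishes on $\Gamma_j$.
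\end{enumerate}
Over $Y_{j+1}$, the vertical distance between $\Gamma_{j+1}$ and $\Gamma_j$ is at most $C\epsilon_j$.
\end{prop}

\begin{proof}
Moving $\xi$ by $\delta_i^3$ changes $\CT$ on $\Lambda_{2R_{i+1}}$ by at most $\delta_i^2$. So it turns $i$-regular sites of $\Lambda_{R_{i+1}}$ into nearly $i$-regular ones. We also use the interpolation inequality on balls of radius $s\le1$,
\begin{equation}\label{eq:interp}
\|f\|_{C^2}\le C\big(s^{-2}\|f\|_\infty+s\|\nabla^3f\|_\infty\big).
\end{equation}

\emph{The initial step.} Work within $\delta_0^3$ of the part of $\Gamma_*$ over $Y_0$. Lemma \ref{lem:apriori}(b) gives $\|(\CT_0^\pm)^{-1}\|\le\delta_0^{-5}$. Hence $\|\nabla^3\sG_0\|\le\delta_0^{-25}$, and \eqref{eq:iota} yields
\[
\sG_0=(I+\sh)^{-1}+O(\delta_0^{-5}\rho^{-M}).
\]
Recall that $\rho^{-M}\le\delta_0^{140d}$. Inequality \eqref{eq:interp} with $s=\delta_0^{27}$ gives $\|\sM_0-\sh\|_{C^2}\le\delta_0$ in half of this neighbourhood. By Lemma \ref{lem:convex}, the largest eigenvalue of $\sM_0$ vanishes on a uniformly concave graph $\Gamma_0$ over $Y_0$, within $\delta_0^5$ of $\Gamma_*$.

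\emph{The cap is singular.} Suppose that $\Gamma_j$ has been constructed. By (1), $\|(\CT_j^\pm)^{-1}\|\le\delta_j^{-5}$. The columns of $(\CT_j^\pm)^{-1}\iota$ solve $\CT w=0$ on the annulus $R_j/9\le|n|\le R_j/2$, which is nearly regular at scale $\max(j-1,0)$. By Lemma \ref{lem:apriori}(a), they are $O(\delta_j^{-5}e^{-cR_j/N_j})$ near $|n|=R_j/4$. Thus
\begin{equation}\label{eq:W}
\|\CT W_j-\iota\|\le\epsilon_j^2.
\end{equation}
At $\xi\in\Gamma_j$ there is a unit vector $v$ with $\sG_jv=v$. Then $u=W_jv$ satisfies $\iota^*u=v$ and $\|Tu\|=\|\CT u-\iota v\|\le\epsilon_j^2$. By \eqref{eq:conc}, we conclude that $\Gamma_j\subset\widehat\Sigma_j(E)$.

\emph{Choice of the next ball.} Apply Lemma \ref{lem:cap} with the parameters \eqref{eq:choice}. The restriction $|n\omega|\le R$ is harmless, since $\widehat\Sigma_j\subset\{|\xi|\le R/2\}$. Outside a set of $y$ of measure $C/R_{j+1}\le|Y_j|/2$, all sites $R_j<|n|\le R_{j+1}$ are $j$-regular at the point of $\Gamma_j$ over $y$. Near these sites $\CT=T$. The set of such $y$ has complexity $R_{j+1}^C$. So it contains a ball $Y_{j+1}$ whose radius is at least $R_{j+1}^{-C}$ times that of $Y_j$. Since $\prod_{i\le j+1}R_i\le R_{j+1}^2$, the exponent in the bound for the radius does not grow with $j$.

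\emph{The next cap.} Within $\delta_j^4$ of the part of $\Gamma_j$ over $Y_{j+1}$, property (1) now holds for $j+1$. Hence $\|(\CT_{j+1}^\pm)^{-1}\|\le\delta_j^{-5}$. Applying these inverses to \eqref{eq:W} gives
\begin{equation}\label{eq:cauchy}
\|W_{j+1}-W_j\|\le\epsilon_j.
\end{equation}
The third derivatives of $\sG_j$ and $\sG_{j+1}$ are at most $\delta_j^{-25}$. By \eqref{eq:interp} with $s=\epsilon_j^{1/3}$, we get $\|\sM_{j+1}-\sM_j\|_{C^2}\le\epsilon_j^{1/4}$ in half of this neighbourhood. Lemma \ref{lem:convex} now gives the graph $\Gamma_{j+1}$ within $C\epsilon_j$ of $\Gamma_j$. Since $C\epsilon_j+\delta_{j+1}^4\le\delta_j^4/2$, both properties hold in its $\delta_{j+1}^4$-neighbourhood.

Finally, $\Gamma_j$ is a connected component of the zero set over $Y_j$ of the largest eigenvalue of $\sM_j$. By (F1) its complexity is $R_j^C$, with $C$ independent of $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
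For each dyadic $\rho$ we have removed from $\Omega$ a set of measure $O(\rho^{-1/4})$. By the Borel--Cantelli lemma, almost every $\omega\in\Omega$ is retained for all large $\rho$. We also assume that $n\omega\ne0$ for $n\ne0$. The intervals $(\rho^\alpha,(4\rho)^\alpha)$ cover a semi-axis, so it suffices to consider $E\in\CI$.

Take $y\in\bigcap Y_j$. The points of $\Gamma_j$ over $y$ converge to a point $\xi$ within $C\epsilon_j$ of every $\Gamma_j$. By \eqref{eq:W} and \eqref{eq:cauchy}, $W_j(\xi)$ converges to a solution of $\CT W=\iota$. The support of $W_j$ and \eqref{eq:cauchy} show that $W$ decays faster than any power of $|n|$. The largest eigenvalue of $\sM_j(\xi)$ tends to zero, so $\iota^*Wv=v$ for some unit vector $v$. Then $Wv\ne0$ and $TWv=0$.

The function $u$ with Fourier coefficients $Wv$ gives the required solution $\psi$. This solution has bounded derivatives and positive mean square. Cutting it off on large balls produces a Weyl sequence.
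\end{proof}

\section{Absolute continuity}\label{sec:ac}

Fix $\omega$ and a large $\rho$ as in the preceding proof. Let $\mu^\xi_{nn'}$ be the matrix entries of the spectral measure of $H(\xi)$.

\subsection{Localisation of the fibres}

\begin{lem}\label{lem:loc}
For every ball $O\subset\R^d$,
\[
\sum_n\int_O|\mu^\xi_{n0}|(\CI)\,d\xi<\infty.
\]
For almost every $\xi$, the restriction of $\mu_{00}^\xi$ to $\CI$ is carried by eigenvalues which have an eigenvector with $|u_n|=O(e^{-|n|^\beta})$, where $\beta=\varkappa^{-2}$.
\end{lem}

\begin{proof}
We use generalised eigenprojections, as in \cite{GK}. Put $\mu^\xi=\sum_n\langle n\rangle^{-2l}\operatorname{tr}\mu^\xi_{nn}$ and $P_E(n,n')=d\mu^\xi_{nn'}/d\mu^\xi$. For $\mu^\xi$-almost every $E$ the matrix $P_E$ is Hermitian, its columns solve $Tu=0$, and $|P_E(n,n')|\le\langle n\rangle^l\langle n'\rangle^l$.

For $R_j<|n|\le R_{j+1}$, let $D_n$ be the set of $\xi$ such that $\xi$ and $\xi+n\omega$ lie in a common $\widehat\Sigma_j(E)$. Lemma \ref{lem:double} gives $|D_n|\le R_{j+1}^{-l-1}$, so $\sum|D_n|<\infty$. If $\xi\notin D_n$, then for every $E\in\CI$ the box of radius $N_j^3$ about either $0$ or $n$ consists of $j$-regular sites. Apply Lemma \ref{lem:apriori}(a) there, to the column indexed by the other point. This gives
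\[
|P_E(n,0)|\le R_{j+1}^Ce^{-N_j^2}\le e^{-|n|^\beta}.
\]
The first claim follows. Almost every $\xi$ lies in finitely many $D_n$, so the columns of $P_E(\cdot,0)$ give the eigenvectors in the second claim.
\end{proof}

\subsection{Absence of flat pieces}

\begin{lem}\label{lem:null}
If $\mathcal Z\subset\CI$ is a compact set of measure zero, then $\mu^\xi_{00}(\mathcal Z)=0$ for almost every $\xi$.
\end{lem}

\begin{proof}
Suppose not. By Lemma \ref{lem:loc} and a countable decomposition, there is a compact set of triples $(\xi,E,u)$ whose projection $X\subset\R^d$ has positive measure, and such that
\[
H(\xi)u=Eu,\qquad E\in\mathcal Z,\qquad\|u\|=1,\qquad|u_n|\le Ce^{-|n|^\beta}.
\]
We may require $|\langle u,u'\rangle|\ge1/2$ for any two triples. The identity
\begin{equation}\label{eq:FH}
(E'-E)\langle u',u\rangle=\langle(H(\xi')-H(\xi))u',u\rangle
\end{equation}
shows that $E=E(\xi)$ is a Lipschitz function on $X$. Its values lie in a null set, so its partial derivatives along $X$ vanish almost everywhere. Let $\xi'\to\xi$ along a coordinate line in \eqref{eq:FH}, taking for $u$ a limit point of $u'$. We find that for almost every $\xi\in X$ and every $q\le d$, there is a triple over $\xi$ with
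\begin{equation}\label{eq:vel}
\langle\partial_qH(\xi)u,u\rangle=0.
\end{equation}

We now make this quantitative. Let $j$ be large, $R=N_j^{2/\beta}$ and $\tau=e^{-N_j^2/4}$. Let $\lambda_1(\xi)<\lambda_2(\xi)<\dots$ be the distinct eigenvalues of $H_R=H_{\Lambda_R}(\xi)$, and let $\pi_i(\xi)$ be the eigenprojections. The $\lambda_i$ and the entries of the $\pi_i$ have complexity $R^C$, the latter being residues of the resolvent. By (F3), outside a subset of $X$ of measure $1/R$,
\[
\|\nabla\pi_i\|\le R^C,\qquad|\nabla(\lambda_i-\lambda_k)|\le R^C\tau\quad\text{whenever }|\lambda_i-\lambda_k|\le\tau.
\]

Take one of the remaining points $\xi$. Truncating $u$ to $\Lambda_R$ causes errors of at most $\tau^2$ in the eigenvalue equation and in \eqref{eq:vel}. So $|\lambda_k-E|\le2\tau^2$ for some $k$. Let $\pi$ be the sum of the $\pi_i$ with $|\lambda_i-\lambda_k|\le\tau$. Then $\|(I-\pi)\one_{\Lambda_R}u\|\le C\tau$. The identities
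\[
\pi_i(\partial_qH_R)\pi_i=(\partial_q\lambda_i)\pi_i,\qquad
\pi_i(\partial_qH_R)\pi_{i'}=(\lambda_{i'}-\lambda_i)\pi_i\,\partial_q\pi_{i'}\quad(i\ne i')
\]
give $\|\pi(\partial_qH_R-\partial_q\lambda_k)\pi\|\le R^C\tau$. Together with \eqref{eq:vel}, this yields $|\nabla\lambda_k(\xi)|\le R^C\tau$.

One index $k$ serves for a subset of $X$ of measure at least $R^{-C}$. By (F2), at least half of this subset is covered by balls of radius $R^{-C}$ on which $\lambda_k$ is smooth and $|\nabla\lambda_k|\le R^C\tau$. One such ball therefore contains a set $X'\subset X$, with $|X'|\ge R^{-C}$, on which $E(\xi)$ varies by at most $R^C\tau\le\delta_j^3$. Let $E_0$ be one of its values on $X'$. By \eqref{eq:conc}, $X'\subset\widehat\Sigma_j(E_0)$. Proposition \ref{prop:thin} gives
\[
R^{-C}\le N_j^Ce^{-7dN_{j-1}},
\]
which is false for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
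Let $\hat f\in C_c^\infty(\R^d;\C^m)$, with the unitary Fourier transform. For $g\in C_c^\infty(\R)$,
\begin{equation}\label{eq:dual}
\langle g(\rho^{1-\alpha}\BA_{\omega,\varphi})f,f\rangle=\sum_ne^{in\cdot\varphi}\int\big\langle g(H(\xi))_{n0}\hat f(\xi),\hat f(\xi+n\omega)\big\rangle\,d\xi.
\end{equation}
Indeed, for $g(E)=(E-z)^{-1}$ with $z$ near a distant point of the imaginary axis, this follows by comparing Neumann series. For $z$ in a bounded set, the Combes--Thomas estimate gives
\[
|(H(\xi)-z)^{-1}_{n0}|\le C|\operatorname{Im}z|^{-1}e^{-c|\operatorname{Im}z||n|}.
\]
So the identity continues analytically to all non-real $z$, and the Helffer--Sj\"ostrand formula gives \eqref{eq:dual}.

By Lemma \ref{lem:loc}, the right side of \eqref{eq:dual} represents the spectral measure of $f$ on $\CI$ as a series of measures which converges in total variation. Since $|\mu^\xi_{n0}(\mathcal Z)|\le|\mu^\xi_{00}(\mathcal Z)|^{1/2}$, Lemma \ref{lem:null} shows that each term vanishes on compact null sets. Hence the spectral measure of $f$ is absolutely continuous on $\CI$, for every $\varphi$. Such $f$ are dense, and the intervals $\rho^{\alpha-1}\CI$ cover a semi-axis.
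\end{proof}

\section{The Dirac operator}\label{sec:dirac}

\begin{proof}[Proof of Theorem \ref{thm:dirac}]
Here $\alpha=1$ and $\mathbf a_0(\xi)=\sum_{j\ge1}\xi_j\gamma_j$. The eigenvalues are $\pm|\xi|$, and both occur because $\gamma_0$ anticommutes with $\mathbf a_0$. The projections are $\Pi_\pm=\frac12(I\pm\mathbf a_0(\xi)/|\xi|)$. The anticommutation relations give
\[
\Pi_\pm\gamma_0\Pi_\pm=0,\qquad\Pi_\pm\gamma_j\Pi_\pm=\pm\frac{\xi_j}{|\xi|}\Pi_\pm\quad(1\le j\le d).
\]
Every Fourier coefficient of the potential is a combination of $I,\gamma_0,\dots,\gamma_d$. So Condition S holds, and Theorem \ref{thm:main} applies on both semi-axes. The same cancellation underlies the treatment of these perturbations in \cite{LMPPS}.
\end{proof}

\begin{exa}
For the $2\times2$ Dirac operator in $\R^2$, and for the Weyl operator $-i\sigma\cdot\nabla$ in $\R^3$, the projections $\Pi_\pm$ have rank one. Theorem \ref{thm:main} therefore allows any Hermitian matrix potential whose entries are trigonometric polynomials.
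\end{exa}

\begin{exa}
Consider $(-i\nabla-A)^2I_m+V$, where the real vector potential $A$ and the Hermitian matrix $V$ are trigonometric polynomials in $\omega x+\varphi$. The first order part is scalar, so Theorem \ref{thm:main} applies in every dimension $d\ge2$. The coefficients of $V$ may depend polynomially on $\omega$. This includes the Pauli operator $(\sigma\cdot(-i\nabla-A))^2+V$.
\end{exa}

\end{document}
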